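\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}\def\F{\mathbb{F}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\N{\mathbb{N}}
\def\GL{{\rm GL}}\def\Tr{{\rm Tr}}\def\Sym{{\rm Sym}\,}\def\St{{\rm St}}
\def\X{\mathcal{X}}\def\U{\mathcal{U}}\def\B{\mathcal{B}}\def\bB{\mathbf{B}}
\def\e{\mathbf{e}}\def\muhat{{\boldsymbol\mu}}\def\ds{\dot\sigma}
\def\fg{\mathfrak{g}}\def\fh{\mathfrak{h}}\def\fk{\mathfrak{k}}\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}\def\fr{\mathfrak{r}}\def\fu{\mathfrak{u}}\def\fv{\mathfrak{v}}

\begin{document}

\title{Tensor products of irreducible characters of finite general linear groups and products of conjugacy classes}
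\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given arbitrary irreducible characters $\X_1,\dots,\X_k$ of $\GL_n(\F_q)$, we express $\langle\X_1\otimes\cdots\otimes\X_k,1\rangle$ in terms of crystals and obtain a necessary and sufficient condition for it to be non-zero when $q$ is large. For characters in the principal series, in particular for unipotent characters, the condition is valid for all $q$. It then says that the product of the corresponding conjugacy classes of $\GL_n(\C)$ contains the identity, and the multiplicity is a polynomial in $q$ with non-negative coefficients whose degree we determine. We also prove a conjecture of Letellier and Nam on tensor squares.
\end{abstract}

\tableofcontents

\section{The main results}

Let $\Xi$ be the direct limit, along the norm maps, of the character groups of the $\F_{q^N}^\times$. We identify it with the group of complex roots of unity of order prime to $q$. Recall that Green \cite{green} indexed the irreducible characters $\X$ of $\GL_n(\F_q)$ by the partition-valued functions $\lambda$ on $\Xi$ with $\lambda(\xi^q)=\lambda(\xi)$ and $\sum_\xi|\lambda(\xi)|=n$. We say that $\X$ is in the \emph{principal series} if $\xi^q=\xi$ whenever $\lambda(\xi)\neq0$. The unipotent character $\U_\mu$ corresponds to $\lambda(1)=\mu$, normalized so that $\U_{(n)}=1$ and $\U_{(1^n)}=\St$. We attach to $\X$ the conjugacy class $C(\X)$ of $\GL_n(\C)$ whose Jordan blocks for the eigenvalue $\xi$ are the columns of $\lambda(\xi)$.

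Fix $g\geq0$ and put $\mathcal E(x)=q^{g\dim C_{\GL_n}(x)}$. For a tuple of irreducible characters, we ask when
$$
m(\X_1,\dots,\X_k):=\langle\mathcal E\otimes\X_1\otimes\cdots\otimes\X_k,1\rangle
$$
is non-zero. Three cases have been treated. Generic tuples are studied in \cite{HLV1,HLV2,L1}. For unipotent characters, Letellier \cite[Theorem 1.2.2]{L2} proved that the multiplicity is a polynomial in $q$ with non-negative coefficients. He gave a criterion for its non-vanishing in terms of roots and of multiplicities for symmetric groups, which include the Kronecker coefficients. Scognamiglio \cite{S} proved positivity and a criterion for split semisimple characters, and left the case of arbitrary characters as an open question. In this paper we make no assumption on the characters.

\subsection{General case}\label{data}

The following data make sense for any conjugacy classes $C_1,\dots,C_k$ of $\GL_n(\C)$. For each eigenvalue $\xi$ of $C_i$, let $\lambda^i(\xi)$ be the partition dual to the Jordan type at $\xi$. Writing these partitions one after the other, we get a sequence $(v^i_1,\dots,v^i_{\ell_i})$ with sum $n$. Let $\xi_{ij}$ be the eigenvalue to which $v^i_j$ belongs.

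Let $Q$ be the comet-shaped quiver with $g$ loops at the central vertex $0$ and with legs $[i,1],\dots,[i,\ell_i-1]$, and let $I$ be its set of vertices. We describe $w\in\Z^I$ by the coordinates $w^i_j=w_{[i,j-1]}-w_{[i,j]}$, where $w_{[i,0]}=w_0$ and $w_{[i,\ell_i]}=0$. Thus the $v^i_j$ define a vector $v$ with $v_0=n$, and the Cartan form is
$$
(w,w')=\sum_{i,j}w^i_jw'^i_j-(2g-2+k)w_0w'_0.
$$
Put $p(w)=1-\frac12(w,w)$ and $\theta^w=\prod_{i,j}\xi_{ij}^{w^i_j}$. Let $R^+$ be the set of positive roots $w$ of $Q$ with $\theta^w=1$. A \emph{decomposition} of a vector is an expression of it as a sum of elements of $R^+$. We define:
\begin{itemize}
\item $\Delta$, the set of real roots $\alpha\in R^+$ with $\alpha_0\leq n$ and with no non-trivial decomposition;
\item $J=\{\alpha\in\Delta\mid\alpha_0=0\}$, which consists of the simple roots $\e_{[i,j]}$ with $\xi_{ij}=\xi_{i,j+1}$;
\item $\B$, the set of $\beta\in\N R^+$ with $\beta_0\leq n$ and $(\beta,\alpha)\leq0$ for all $\alpha\in\Delta$;
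\item $D(\beta)$, the maximum of $\sum_ap(\gamma_a)$ over the decompositions $\beta=\sum_a\gamma_a$.
\end{itemize}
These sets are finite, $0\in\B$, and $D(\beta)$ is computed in Lemma \ref{roots}.

For $\beta\in\B$, let $\Gamma(\beta)$ be the graph on $\Delta\sqcup\{\infty\}$ with $-(\alpha,\alpha')$ edges between distinct $\alpha,\alpha'\in\Delta$ and $-(\beta,\alpha)$ edges between $\infty$ and $\alpha$. Let $\bB(\beta)$ be the finite set of elements $b$ of Kashiwara's crystal $B(\infty)$ for $\Gamma(\beta)$ such that
\begin{equation}\label{crystal}
{\rm wt}(b)=\e_\infty+\sum_{\alpha\in\Delta}n_\alpha\e_\alpha\ \text{ with }\ \beta+\sum_\alpha n_\alpha\alpha=v,\qquad \varepsilon_\alpha(b)=\varepsilon^*_\alpha(b)=0\ \text{ for all }\alpha\in J.
\end{equation}

Now take $C_i=C(\X_i)$. Let $\sigma$ be the permutation of the coordinates which sends the $a$-th row of $\lambda^i(\xi)$ to the $a$-th row of $\lambda^i(\xi^q)$. It preserves $v$, $R^+$, $\Delta$, $J$ and $\B$. If it fixes $\beta$, it acts on $\Gamma(\beta)$ and hence on $\bB(\beta)$. Here is our main result.

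\begin{theorem}\label{main}
Let $\X_1,\dots,\X_k$ be any irreducible characters of $\GL_n(\F_q)$.

\noindent(i) We have
$$
m(\X_1,\dots,\X_k)=\sum_{\beta\in\B^\sigma}\#\bB(\beta)^\sigma\cdot c_\beta(q),
$$
where $c_\beta(t)\in\Z[t]$ depends only on $(Q,R^+,\sigma,\beta)$, has degree $D(\beta)$ and has positive leading coefficient.

\noindent(ii) There is a constant $q_0=q_0(n,k,g)$ such that, for $q\geq q_0$, the multiplicity is non-zero if and only if $\bB(\beta)^\sigma\neq\emptyset$ for some $\beta\in\B^\sigma$.

\noindent(iii) If the $\X_i$ are in the principal series, then $\sigma=1$, the $c_\beta(t)$ have non-negative coefficients, and (ii) holds for every $q$.
\end{theorem}

Outside the principal series the coefficients can be negative, and (ii) can fail for small $q$ (see \S\ref{ex}). When $g\geq1$ we have $\Delta=J$, only $\beta=v$ contributes, and the criterion is $\theta^v=1$. The substantial case is $g=0$.

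\subsubsection{Connection with products of conjugacy classes}

Assume that $g=0$, and consider the equation
\begin{equation}\label{DS}
A_1\cdots A_k=1,\qquad A_i\in C_i.
\end{equation}
Crawley-Boevey \cite{CB2} determined when it has a solution in the closures of the classes. The existence of an irreducible solution is the Deligne--Simpson problem, settled in \cite{CBS,CBH,Shu}; see also \cite{H}. We need a third version, with exact classes and no irreducibility. Let $\mathcal M$ be the image of the set of solutions of (\ref{DS}) in the affine quotient $\GL_n(\C)^k/\!/\GL_n(\C)$.

\begin{theorem}\label{classes}
Let $C_1,\dots,C_k$ be any conjugacy classes of $\GL_n(\C)$. Equation (\ref{DS}) has a solution if and only if $\bB(\beta)\neq\emptyset$ for some $\beta\in\B$. In that case $\dim\mathcal M=2\max\{D(\beta)\mid\bB(\beta)\neq\emptyset\}$.
\end{theorem}

\begin{theorem}\label{compare}
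Let $\X_1,\dots,\X_k$ be irreducible characters of $\GL_n(\F_q)$ and put $C_i=C(\X_i)$.

\noindent(i) If $\langle\X_1\otimes\cdots\otimes\X_k,1\rangle\neq0$, then (\ref{DS}) has a solution.

\noindent(ii) In the principal series the converse holds for every $q$, and the polynomial in Theorem \ref{main}(i) then has degree $\frac12\dim\mathcal M$.

\noindent(iii) If (\ref{DS}) has an irreducible solution and $q\geq q_0$, then $\langle\X_1\otimes\cdots\otimes\X_k,1\rangle\neq0$.
\end{theorem}

The converse of (i) fails for cuspidal characters, even for large $q$ (see \S\ref{ex}).

\subsection{Unipotent case}

Write $C_\mu=C(\U_\mu)$ for the unipotent class with Jordan type $\mu'$. For a multi-partition $\muhat=(\mu^1,\dots,\mu^k)$ of $n$, let $U_\muhat(t)$ be the polynomial of \cite{L2}, so that $U_\muhat(q)=m(\U_{\mu^1},\dots,\U_{\mu^k})$. Unipotent characters are real and unipotent classes are stable under inversion. Theorem \ref{compare}(ii) therefore turns the criterion of \cite{L2} into the following statement.

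\begin{corollary}
The character $\U_\nu$ occurs in $\U_{\mu^1}\otimes\cdots\otimes\U_{\mu^k}$ if and only if $C_\nu\subset C_{\mu^1}\cdots C_{\mu^k}$.
\end{corollary}

Theorem \ref{main} gives the degree of every $U_\muhat(t)$. Put $d_\muhat=2p(v)$. By \cite[Theorem 1.2.5]{L2} the degree is $d_\muhat/2$ when $(2g-2+k)n-\sum_i\mu^i_1\geq2$. We can now treat the whole fundamental region.

\begin{corollary}\label{degree}
Assume that $(2g-2+k)n\geq\sum_i\mu^i_1$. If $d_\muhat>2$, then $U_\muhat(t)$ has degree $d_\muhat/2$. If $d_\muhat=2$, its degree is the greatest common divisor of all the $\mu^i_j$.
\end{corollary}

\begin{theorem}\label{explicit}
(i) The Steinberg character occurs in $\U_{\mu^1}\otimes\cdots\otimes\U_{\mu^k}$ if and only if $\sum_i(n-\mu^i_1)\geq n-1$.

\noindent(ii) If $\nu$ has $a$ columns of odd length and $2\mu_1\leq n+a$, then $\U_\nu$ occurs in $\U_\mu\otimes\U_\mu$.

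\noindent(iii) If $\mu_1\leq\lceil n/2\rceil$, then $\U_\mu\otimes\U_\mu$ contains every unipotent character. Otherwise it does not contain $\St$.
\end{theorem}

Assertion (iii) is the conjecture of Letellier and Nam \cite{LN}, who proved it for staircase partitions and checked it for $n\leq8$.

Our general criterion is a finite combinatorial test. We do not obtain a list of linear inequalities as in Horn's problem, and we do not know whether $\{\muhat\mid U_\muhat\neq0\}$ is saturated.

The proofs rest on three earlier results: the description of Kac polynomials by a Borcherds algebra \cite{DHS}, the local structure of 2-Calabi--Yau categories \cite{BGV,D}, and the geometric construction of $B(\infty)$ \cite{KS}. The vertex $\infty$ is the framing device of \cite{CB1}, and \S\ref{signs} adapts the method of twining characters \cite{FRS}.

\section{Preliminaries}

\subsection{Roots of comet-shaped quivers}

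We use the following facts on the root system of $Q$ \cite{K1,K2}.

(R1) If $\alpha$ is a real root, $\gamma$ is a root and $c=(\gamma,\alpha)>0$, then $\gamma-\alpha,\dots,\gamma-c\alpha=s_\alpha\gamma$ are roots or zero.

(R2) The positive imaginary roots satisfy $\gamma_0>0$ and are permuted by the Weyl group. The sum of two of them is a root, and so is any lattice point on the ray of one of them.

(R3) Two positive imaginary roots satisfy $(\gamma,\gamma')\leq0$ and $(\gamma,\gamma')^2\geq(\gamma,\gamma)(\gamma',\gamma')$, with equality in the latter only if they are proportional. In particular, if they are orthogonal, they are isotropic and proportional.

For the sum in (R2), take a Weyl conjugate of minimal height. It has connected support, so it lies in the fundamental region. The second inequality of (R3) is the reversed Cauchy--Schwarz inequality, which applies because the form is positive definite on the hyperplane $w_0=0$.

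The reflections at the vertices of the legs permute the coordinates $w^i_j$. Hence a root with $w_0>0$ has all $w^i_j\geq0$. We also have
\begin{equation}\label{p}
p(\gamma+\gamma')=p(\gamma)+p(\gamma')-1-(\gamma,\gamma').
\end{equation}
By (R1) and (R2), two terms of a decomposition with $(\gamma,\gamma')<0$ can be \emph{merged}, that is, replaced by their sum. By (\ref{p}) this does not decrease $\sum p$.

\begin{lemma}\label{real}
(i) If $\alpha\in\Delta$ and $\gamma\in R^+-\{\alpha\}$, then $\gamma-\alpha$ is not a negative root and $s_\alpha\gamma\in R^+$. If also $\gamma\in\Delta$, then $\gamma-\alpha$ is not a root and $(\gamma,\alpha)\leq0$.

\noindent(ii) If $\gamma\in R^+$ is real and $\gamma_0\leq n$, then $(\gamma,\alpha)>0$ for some $\alpha\in\Delta$, and $\gamma\in\N\Delta$.
\end{lemma}

\begin{proof}
(i) If $\alpha-\gamma$ were a positive root, then $\gamma+(\alpha-\gamma)$ would be a decomposition of $\alpha$. The rest follows from (R1).

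(ii) An imaginary root $\gamma'\in R^+$ with $c=(\gamma',\alpha)>0$ decomposes as $s_\alpha\gamma'+c\alpha$. So, by induction on the height, $\gamma$ is a sum of elements of $\Delta$ and of imaginary roots lying in $\B$. A summand of the second kind has non-positive product with every summand, hence with $\gamma$. As $(\gamma,\gamma)=2$, some summand $\alpha\in\Delta$ has $(\gamma,\alpha)>0$. If $\gamma\neq\alpha$, apply induction to $s_\alpha\gamma$.
\end{proof}

\subsection{A technical result}

Call a decomposition of $\beta$ \emph{optimal} if $\sum p=D(\beta)$. Call a root $\beta\in\B$ \emph{simple} if its only optimal decomposition is the trivial one. This is the numerical condition of \cite[Theorem 1.1]{CBS}.

\begin{lemma}\label{roots}
Let $\beta\in\B-\{0\}$. Then $\beta$ is an imaginary root.

\noindent(i) If $(\beta,\beta)=0$, write $\beta=m\delta$ with $\delta$ the smallest element of $R^+$ on its ray. Then $D(\beta)=m$, and the only optimal decomposition is $\delta+\cdots+\delta$. In particular $\delta$ is simple.

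\noindent(ii) If $(\beta,\beta)<0$, then $D(\beta)=p(\beta)$. If moreover $\beta$ is not simple, it has an optimal decomposition into two imaginary roots.

\noindent(iii) If $\sigma\beta=\beta$, then $\sigma$ fixes each term of any optimal decomposition of $\beta$ into imaginary roots.
\end{lemma}

\begin{proof}
By Lemma \ref{real}(ii), a real term $\gamma$ of a decomposition of $\beta$ satisfies $(\beta,\gamma)\leq0$. Consider a decomposition in which distinct terms have non-negative products. A real term would give $(\beta,\gamma)\geq2$, so all terms are imaginary. By (R3), either there is a single term, or the terms are isotropic and proportional. By merging, this applies to an optimal decomposition with the fewest terms. Hence $\beta$ is an imaginary root, and $D(\beta)=p(\beta)$ if $(\beta,\beta)<0$.

(i) All terms $\gamma$ of a decomposition satisfy $(\beta,\gamma)\leq0$, and these numbers add up to $0$. So the imaginary terms are multiples of $\delta$, and each has $p=1$. The real terms have $p=0$. The claim follows.

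(ii) Take a non-trivial optimal decomposition with the fewest terms. By the first paragraph two of its terms can be merged, and the result must be the trivial decomposition. Thus $\beta=\gamma_1+\gamma_2$, and $(\gamma_1,\gamma_2)=-1$ by (\ref{p}). Since $(\beta,\gamma_a)=(\gamma_a,\gamma_a)-1$, neither term is real.

(iii) By (i) we may assume that $(\beta,\beta)<0$ and that there are $s\geq2$ terms $\gamma_a$. By (\ref{p}) we have $\sum_{a<b}(\gamma_a,\gamma_b)=1-s$. Join $a$ and $b$ when $(\gamma_a,\gamma_b)\neq0$. By (R3) this is a complete multipartite graph, with at least one and at most $s-1$ edges. So it is a star, and its edges have product $-1$. If $s\geq3$, the leaves are isotropic and proportional, hence equal. If $s=2$, one of the terms is isotropic by (R3), as the form is even. In both cases the terms are $\gamma,\delta,\dots,\delta$, with $(\delta,\delta)=0$ and $(\beta,\delta)=-1$.

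It suffices to show that $\delta'=\sigma\delta$ equals $\delta$. If not, $\delta$ and $\delta'$ are not proportional, and (R3) gives
$$
4=(\beta,\delta+\delta')^2\geq(\beta,\beta)(\delta+\delta',\delta+\delta')\geq4.
$$
Hence $\beta=\delta+\delta'$ and $(\delta,\delta')=-1$. The vector $\alpha=\delta-\delta'$ has $\alpha_0=0$ and $(\alpha,\alpha)=2$, so it is a root. It satisfies $\theta^\alpha=1$ and $\sigma\alpha=-\alpha$. This contradicts $\sigma R^+=R^+$.
\end{proof}

\subsection{The Borcherds algebra}\label{borcherds}

Let $A_w(t)$ be the Kac polynomial of $Q$. It is non-zero exactly when $w$ is a positive root, and it is then monic of degree $p(w)$ \cite{K1}. We use the following theorem of Davison, Hennecart and Schlegel Mejia \cite[Theorem 1.2 and \S1.3]{DHS}, which was conjectured by Bozec and Schiffmann \cite{BS}.

\begin{theorem}
There is a Borcherds algebra $\fg=\fn^-\oplus\fh\oplus\fn$, defined over $\Q$ and graded by $\Z^I\times\Z$, with Cartan form $(\,,\,)$, whose real simple roots are the $\e_j$ for the loop-free vertices $j$, placed in degree $0$, and such that $\sum_d\dim(\fn_w^d)\,t^d=A_w(t)$ for all $w$.
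\end{theorem}

We call $w$ the weight and $d$ the degree. For a positive root $\gamma$, let $x_\gamma$ span the line $\fn_\gamma^{p(\gamma)}$. Each positive real root $\alpha$ gives an $\mathfrak{sl}_2$-triple $(e_\alpha,h_\alpha,f_\alpha)$ of degree $0$. It acts locally finitely on $\fg$, and $h_\alpha$ acts in weight $w$ by $(w,\alpha)$.

Put $E_i=\C^{\ell_i}$ and $\mathbf L=\prod_i\GL(E_i)$. The triples attached to the legs integrate to an action of $\prod_i{\rm SL}(E_i)$ on $\fg$ by automorphisms. We extend it to $\mathbf L$ by letting the diagonal torus act in weight $w$ by the character $(w^i_j)$. The $f_\alpha$, for $\alpha=\e_{[i,j]}$, are then the raising operators. Put $\fu=\bigoplus_{w_0>0}\fn_w$.

Let $\Omega(t)=\sum_\lambda\mathcal H_\lambda(t)\prod_i\tilde H_\lambda(\mathbf x_i;t)$ be the Cauchy function of \cite[\S2.5]{L2}. Here $\tilde H_\lambda$ is the modified Hall--Littlewood function, and $\mathcal H_\lambda(q)=\mathcal E(x)/|C_{\GL_{|\lambda|}(\F_q)}(x)|$ for $x$ unipotent of type $\lambda$. Put $\mathbb V(t)=(t-1)\,{\rm Log}\,\Omega(t)$. By \cite{HLV2}, the coefficients of $\mathbb V(t)$ in the monomial basis are the $A_w(t)$. In other words:
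\begin{equation}\label{char}
\text{the graded character of the $\mathbf L$-module $\fu$ is $\mathbb V(t)$.}
\end{equation}

\begin{lemma}\label{extremal}
Let $\gamma$ be a root with $\gamma_0>0$, and let $E_i^c\subset E_i$ be spanned by the basis vectors $j$ with $\gamma^i_j=c$. If $h\in\mathbf L$ preserves all the $E_i^c$, then $hx_\gamma=\prod_{i,c}\det(h|E_i^c)^c\,x_\gamma$.
\end{lemma}

\begin{proof}
By (\ref{p}), for a positive real root $\alpha$ with $(\gamma,\alpha)\leq0$ we have
\begin{equation}\label{top}
p(\gamma-\alpha)<p(\gamma),\qquad\text{and therefore}\qquad [f_\alpha,x_\gamma]=0.
\end{equation}
After permuting the coordinates we may assume that $\gamma^i_1\geq\gamma^i_2\geq\cdots$ for all $i$. Then $x_\gamma$ is a highest weight vector for $\mathbf L$, and the formula follows.
\end{proof}

Let $\fk$ be the derived Kac--Moody algebra with Cartan matrix $((\alpha,\alpha'))_{\alpha,\alpha'\in\Delta}$. We grade it by $\Z^I$, giving $e_\alpha$ the weight $\alpha$. By Lemma \ref{real}(i), the triples attached to $\Delta$ satisfy the Serre relations, so they define a homomorphism $\fk\to\fg$. It is injective on the positive part $\fk^+$. Indeed, an element of minimal height in the kernel commutes with all $f_\alpha$, and so vanishes \cite[Lemma 1.5]{K2}. Put
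$$
\fn^\theta=\bigoplus_{w\in R^+}\fn_w,\qquad \fu^\theta=\fu\cap\fn^\theta,\qquad \fv=\fu\cap\fk^+,\qquad \fr=\fn^\theta/\fk^+=\fu^\theta/\fv.
$$
By Lemma \ref{real}(i), the space $\fn^\theta+\fh+\fk^-$ is stable under $\fk$. Its quotient by $\fk+\fh$ is $\fr$, which is thus an integrable $\fk$-module. By Lemma \ref{real}(ii) and induction on the height, $\fr_\gamma=0$ if $\gamma$ is real and $\gamma_0\leq n$. If $\gamma\in R^+$ is imaginary, $x_\gamma$ is non-zero in $\fr$, because $\fk^+$ lies in degree $0$.

Let $L(\beta)$ be the irreducible $\fk$-module generated by a vector of weight $\beta$ which is killed by the $f_\alpha$. Complete reducibility \cite[Theorem 10.7]{K2} gives
\begin{equation}\label{sym}
\Sym\fr=\bigoplus_\beta P_\beta\otimes L(\beta),
\end{equation}
where $P_\beta$ is the graded space of vectors of weight $\beta$ killed by all $f_\alpha$. If $P_\beta\neq0$ and $\beta_0\leq n$, then $\beta\in\B$.

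\begin{lemma}\label{P}
For $\beta\in\B$, the highest degree occurring in $P_\beta$ is $D(\beta)$. In this degree, $P_\beta$ is contained in the span of the monomials $x_{\gamma_1}\cdots x_{\gamma_s}$, where $\gamma_1+\cdots+\gamma_s$ is an optimal decomposition of $\beta$ into imaginary roots.
\end{lemma}

\begin{proof}
The space $(\Sym\fr)_\beta$ vanishes above degree $D(\beta)$, and in that degree it is spanned by these monomials. By Lemma \ref{roots} and (\ref{top}), the space $P_\beta$ contains an element of degree $D(\beta)$, namely $1$ if $\beta=0$, $x_\delta^m$ if $\beta=m\delta$ is isotropic, and $x_\beta$ otherwise.
\end{proof}

\begin{lemma}\label{tensor}
For $\beta\in\B$ there are simple roots $\beta_1,\dots,\beta_s\in\B$ such that $\sum_up(\beta_u)\geq D(\beta)$ and $L(\beta)$ is a graded summand of $L(\beta_1)\otimes\cdots\otimes L(\beta_s)$.
\end{lemma}

\begin{proof}
We use induction on $\beta_0$. The cases where $\beta$ is zero or simple are trivial. If $\beta=m\delta$ is isotropic, then $L(\beta)\subset L(\delta)^{\otimes m}$. In the remaining case, let $\beta=\gamma_1+\gamma_2$ be as in Lemma \ref{roots}(ii). Write $\gamma_a=w_a\gamma'_a$ with $\gamma'_a\in\B$ and $w_a$ in the Weyl group of $\fk$. The PRV theorem for symmetrizable Kac--Moody algebras \cite[\S7]{Li} says that, when $w_1\gamma'_1+w_2\gamma'_2$ is antidominant, $L(w_1\gamma'_1+w_2\gamma'_2)$ occurs in $L(\gamma'_1)\otimes L(\gamma'_2)$. Since $D(\gamma'_1)+D(\gamma'_2)\geq p(\gamma_1)+p(\gamma_2)=D(\beta)$, we conclude by induction.
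\end{proof}

\subsection{Crystals}

For $\beta_1,\dots,\beta_s\in\B$, define $\Gamma=\Gamma(\beta_1,\dots,\beta_s)$ as in \S\ref{data}, with one new vertex $\infty_u$ for each $\beta_u$ and no edges between new vertices. Define $\bB(\beta_1,\dots,\beta_s)$ by (\ref{crystal}), with $\sum_u\e_{\infty_u}$ and $\sum_u\beta_u$ in place of $\e_\infty$ and $\beta$.

If $N$ is a $\Z^I$-graded locally finite module for the triples attached to $J$, put
$$
N[v]=\{x\in N_v\mid f_\alpha x=0\text{ for all }\alpha\in J\}\simeq N_v\Big/\sum_{\alpha\in J}e_\alpha N_{v-\alpha}.
$$

\begin{lemma}\label{basis}
(i) The canonical basis of $\Gamma(\beta)$ induces a basis of $(U(\fv)\otimes L(\beta))[v]$ indexed by $\bB(\beta)$.

\noindent(ii) The following are equivalent:

(a) $\bB(\beta_1,\dots,\beta_s)\neq\emptyset$;

(b) $(U(\fv)\otimes L(\beta_1)\otimes\cdots\otimes L(\beta_s))[v]\neq0$;

(c) the preprojective algebra $\Pi_\Gamma$ has a nilpotent module of dimension $\sum_u\e_{\infty_u}+\sum_\alpha n_\alpha\e_\alpha$, with $\sum_u\beta_u+\sum_\alpha n_\alpha\alpha=v$, which has no simple submodule or quotient supported at a vertex of $J$.
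\end{lemma}

\begin{proof}
The positive part of the Kac--Moody algebra of $\Gamma$ is $\fk^+\ltimes\fm$, where $\fm$ is the sum of the root spaces involving a new vertex. Let $U$ be its enveloping algebra. The Lie algebra $\fm$ is generated by the $\fk$-submodules generated by the $e_{\infty_u}$. These are integrable lowest weight modules, so they are the $L(\beta_u)$. Let $U_1\subset U(\fm)$ be the part of degree one at every new vertex. It is a quotient of a sum of $s!$ copies of $\bigotimes_uL(\beta_u)$, and by the PBW theorem it contains one such copy. For $s=1$ it equals $L(\beta_1)$.

We have $U/\sum_{\alpha\in J}Ue_\alpha\simeq U(\fv)\otimes U(\fm)$, and under this isomorphism left multiplication by $e_\alpha$, for $\alpha\in J$, becomes the adjoint action. The subspaces $e_\alpha U$ and $Ue_\alpha$ are spanned by the canonical basis elements with $\varepsilon_\alpha>0$ and $\varepsilon^*_\alpha>0$ respectively \cite[\S14.3]{Lu1}. Hence $\bB(\beta_1,\dots,\beta_s)$ gives a basis of $(U(\fv)\otimes U_1)[v]$. This proves (i) and (a)$\Leftrightarrow$(b).

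By \cite{KS}, the crystal $B(\infty)$ is the set of irreducible components of the varieties of nilpotent $\Pi_\Gamma$-modules, and $\varepsilon_\alpha,\varepsilon^*_\alpha$ are the generic multiplicities of the simple module at $\alpha$ in the top and the socle. Their vanishing is an open condition, so (a)$\Leftrightarrow$(c).
\end{proof}

\section{Tensor products of irreducible characters}

\subsection{A trace formula}

Write $E_i=\bigoplus_\xi E_{i,\xi}$, where $E_{i,\xi}$ is spanned by the basis vectors $j$ with $\xi_{ij}=\xi$. In each Frobenius orbit $\varphi\subset\Xi$ choose a point $\xi_\varphi$. Let $\ds\in\mathbf L$ be the permutation matrix of $\sigma$, multiplied by $(-1)^{|\varphi|-1}$ on each $E_{i,\xi_\varphi}$. Then $\ds$ has determinant $1$ on each cycle of $\sigma$. It normalizes $K=\prod_{i,\xi}\GL(E_{i,\xi})$, and it preserves $\fu^\theta$ and $\fv$.

The next formula extends \cite[Proposition 1.2.1]{L2} and the main formula of \cite{S}. We write $q^{\deg}$ for the operator which acts by $q^d$ in degree $d$.

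\begin{proposition}\label{trace}
We have $m(\X_1,\dots,\X_k)=\Tr\left(\ds q^{\deg},(\Sym\fu^\theta)[v]\right)$.
\end{proposition}

\begin{proof}
We first recall Green's formula \cite[IV, \S\S4--6]{M}. Our partitions are dual to those used there. Take an alphabet $X_f$ for each Frobenius orbit $f\subset\overline{\F}{}^\times_q$. Put $\tilde p_N(x)=p_{N/|f|}(X_f)$ for $x\in f\cap\F_{q^N}$. For $\xi\in\varphi$ and $N=r|\varphi|$, put
$$
p_r(\varphi)=(-1)^{r(|\varphi|-1)}\sum_{x\in\F_{q^N}^\times}\langle\xi,x\rangle_N\,\tilde p_N(x),
$$
where $\langle\xi,\cdot\rangle_N$ is $\xi$ viewed as a character of $\F_{q^N}^\times$. Then the value of the character $\X_\lambda$ on the class $c=(c(f))_f$ is the coefficient of $\prod_f\tilde P_{c(f)}(X_f;q^{|f|})$ in $\prod_\varphi s_{\lambda(\varphi)}(\varphi)$. Here $\{\tilde P_\mu\}$ is the basis dual to $\{\tilde H_\mu\}$.

Let $y\in K$ be diagonal, with eigenvalues $y_{i,\varphi}$ on $E_{i,\xi_\varphi}$, and trivial on the other $E_{i,\xi}$. Put $\kappa=\ds y$. For $\xi\in\varphi$ and $N=r|\varphi|$ we have
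$$
\Tr(\kappa^N,E_{i,\xi})=(-1)^{r(|\varphi|-1)}p_r(y_{i,\varphi}).
$$
For $x\in\F_{q^N}^\times$ define a formal alphabet $Y^i_{x,N}$ by
$$
p_j[Y^i_{x,N}]=\sum_{\xi^{q^{jN}}=\xi}\langle\xi,x\rangle_{jN}\Tr(\kappa^{jN},E_{i,\xi}).
$$
Put $Y^i_f=Y^i_{x,|f|}$ for any $x\in f$. With this notation,
$$
\sum_{\varphi,r}\frac1r\,p_r(\varphi)\,p_r(y_{i,\varphi})=\sum_{f,j}\frac1j\,p_j(X_f)\,p_j[Y^i_f].
$$
Exponentiating and using Cauchy's identity on both sides, we obtain
$$
\sum_\lambda\X_\lambda(c)\prod_\varphi s_{\lambda(\varphi)}(y_{i,\varphi})=\prod_f\tilde H_{c(f)}[Y^i_f;q^{|f|}].
$$
Multiply these identities for $i=1,\dots,k$, and sum over the classes of all the groups $\GL_{n'}(\F_q)$ with weights $\prod_f\mathcal H_{c(f)}(q^{|f|})$. This gives
$$
Z:=\sum_{\lambda^1,\dots,\lambda^k}m(\X_{\lambda^1},\dots,\X_{\lambda^k})\prod_{i,\varphi}s_{\lambda^i(\varphi)}(y_{i,\varphi})=\prod_f\Omega[Y^1_f,\dots,Y^k_f;q^{|f|}].
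$$
Since $p_{jr}[Y^i_f]=p_j[Y^i_{x,r|f|}]$ for $x\in f$, the definition of $\mathbb V$ yields
\begin{equation}\label{logZ}
\log Z=\sum_{N\geq1}\frac1N\cdot\frac1{q^N-1}\sum_{x\in\F_{q^N}^\times}\mathbb V[Y^1_{x,N},\dots,Y^k_{x,N};q^N].
\end{equation}

Fix $N$, and choose an extension $\F$ of $\F_{q^N}$ such that all the $\xi_{ij}$ are characters of $\F^\times$. For $\tilde x\in\F^\times$ with norm $x\in\F_{q^N}^\times$, let $h_{\tilde x}\in K$ act on $E_{i,\xi}$ by $\xi(\tilde x)$. If $\xi^{q^{jN}}=\xi$, then $\prod_{l<j}\xi^{q^{lN}}(\tilde x)=\langle\xi,x\rangle_{jN}$. Hence $p_j[Y^i_{x,N}]=\Tr((\kappa^Nh_{\tilde x})^j,E_i)$. By (\ref{char}),
$$
\mathbb V[Y^1_{x,N},\dots,Y^k_{x,N};q^N]=\Tr(\kappa^Nh_{\tilde x}\,q^{N\deg},\fu).
$$
The element $h_{\tilde x}$ acts on $\fu_w$ by $\theta^w(\tilde x)$. So its average over $\tilde x$ is the projection onto $\fu^\theta$. As the norm is surjective, (\ref{logZ}) becomes $\log Z=\sum_N\frac1N\Tr((\kappa q^{\deg})^N,\fu^\theta)$. That is,
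$$
Z=\Tr(\ds y\,q^{\deg},\Sym\fu^\theta).
$$

Now decompose $\Sym\fu^\theta$ under $K$. Only the isotypic components with $\sigma$-fixed highest weight contribute to the trace. The component of $v$ is $(\Sym\fu^\theta)[v]\otimes\bigotimes_{i,\xi}S_{\lambda^i(\xi)}(E_{i,\xi})$. On it, $\ds$ acts as the tensor product of its action on the first factor and of the permutation $\sigma$ of the other factors. This component therefore contributes $\Tr(\ds q^{\deg},(\Sym\fu^\theta)[v])\prod_{i,\varphi}s_{\lambda^i(\varphi)}(y_{i,\varphi})$. The other components contribute other products of Schur polynomials, and we compare coefficients.
\end{proof}

\subsection{Signs}\label{signs}

We have $\ds e_\alpha=z_\alpha e_{\sigma\alpha}$ for some scalars $z_\alpha$, and $\ds$ induces an automorphism of $\fk$. If $\sigma\beta=\beta$, we let $\ds$ act on $L(\beta)$ compatibly with this automorphism, fixing the lowest weight vector.

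\begin{proposition}\label{fixed}
For $\beta\in\B^\sigma$ we have $\Tr\left(\ds,(U(\fv)\otimes L(\beta))[v]\right)=\#\bB(\beta)^\sigma$.
\end{proposition}

\begin{proof}
Let $\fn_\Gamma$ be the positive part of the Kac--Moody algebra of $\Gamma(\beta)$, and extend $\ds$ to it by $\ds e_\infty=e_\infty$. The graph automorphism $\sigma$ permutes the canonical basis. If it fixes $b$, then ${\rm wt}(b)=\sum_On_O\e_O$, where $O$ runs over the $\sigma$-orbits of vertices and $\e_O=\sum_{\alpha\in O}\e_\alpha$. Moreover $\ds b=\prod_Oz_O^{n_O}\,b$, where $z_O=\prod_{\alpha\in O}z_\alpha$ is the scalar by which $\ds^{|O|}$ acts on $e_\alpha$. By Lemma \ref{basis}(i), it suffices to prove two claims:

(1) $n_O$ is even if two vertices of $O$ are adjacent;

(2) $z_O=\pm1$, and $z_O=1$ if no two vertices of $O$ are adjacent.

\medskip
Let us prove (1). Since $b$ is fixed, $\sigma$ has positive trace on $U(\fn_\Gamma)_{{\rm wt}(b)}$. By the Euler--Poincar\'e principle, the generating series of the traces of $\sigma$ on the weight spaces of $U(\fn_\Gamma)$ is inverse to the alternating sum of its traces on $H_*(\fn_\Gamma)$. This homology is a sum of lines of weights $\rho-w\rho$, with $w$ in the Weyl group $W$ of $\Gamma(\beta)$ \cite{GL}. So ${\rm wt}(b)$ lies in the lattice spanned by the $\rho-w\rho$ with $w\in W^\sigma$.

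The group $W^\sigma$ is generated by the longest elements $w_O$ of the orbits $O$ of finite type \cite[Appendix]{Lu2}. Such an orbit is a regular graph, so it is a union of diagrams $A_1$ or a union of diagrams $A_2$. The element $w_O$ changes a $\sigma$-invariant integral weight by a multiple of $\e_O$ in the first case, and by a multiple of $2\e_O$ in the second. This proves (1).

Let us prove (2). It is clear for $O=\{\infty\}$. It is also clear for $O\subset J$, since $\ds^{|O|}$ is then a scalar on the relevant $E_{i,\xi}$. Otherwise let $\alpha\in O$ and $r=|O|$. A cycle of $\sigma$ of length $d$ on the coordinates splits into $h=\gcd(d,r)$ cycles $c$ of $\sigma^r$, of length $|c|=d/h$. On each of them $\alpha$ takes a constant value $\alpha(c)$, and $\ds^r$ has determinant
$$
(-1)^{d/h-1+(d-1)r/h}.
$$
This is $-1$ exactly when $d$ is even and both $d/h$ and $r/h$ are odd. Call such a cycle $c$ negative. By Lemma \ref{extremal} we have $z_O=(-1)^a$, where $a$ is the sum of the $\alpha(c)$ over the negative cycles. If $r$ is odd there are none.

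Suppose that $r$ is even and put $\tau=\sigma^{r/2}$. Then $\tau$ is an involution on the set of cycles $c$, and it moves those for which $r/h$ is odd. Thus the negative cycles are exactly the moved cycles of odd length. If $(\alpha,\tau\alpha)=0$, then
$$
2=\tfrac12(\alpha-\tau\alpha,\alpha-\tau\alpha)=\sum_{\{c,\tau c\}}|c|\,\big(\alpha(c)-\alpha(\tau c)\big)^2\equiv a\pmod2.
$$
Hence $z_O=1$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
The group generated by $K$ and $\ds$ is reductive. So $\Sym\fu^\theta\simeq U(\fv)\otimes\Sym\fr$ as graded modules for this group. By (\ref{sym}),
$$
(\Sym\fu^\theta)[v]\simeq\bigoplus_{\beta\in\B}P_\beta\otimes(U(\fv)\otimes L(\beta))[v],
$$
and $\ds$ sends the summand $\beta$ to the summand $\sigma\beta$. Propositions \ref{trace} and \ref{fixed} give the formula in (i), with
$$
c_\beta(t)=\sum_d\Tr(\ds,P_\beta^d)\,t^d.
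$$
The coefficients are integers, because $\ds$ has finite order and is defined over $\Q$. By Lemmas \ref{roots}(iii) and \ref{extremal}, the element $\ds$ fixes every monomial in Lemma \ref{P}. So $c_\beta(t)$ has degree $D(\beta)$ and leading coefficient $\dim P_\beta^{D(\beta)}>0$. This proves (i).

As $\ell_i\leq n$, only finitely many quivers $Q$ and roots $\beta$ occur for given $n,k,g$. Let $q_0$ be an upper bound for the dimensions of the spaces $(\Sym\fu)_\beta$. The absolute values of the coefficients of $c_\beta$ add up to at most $q_0$, so $c_\beta(q)>0$ for $q\geq q_0$. This proves (ii). In the principal series $\ds=1$, which gives (iii).
\end{proof}

\subsection{Products of conjugacy classes}

Here $g=0$ and the classes $C_i$ are arbitrary. Let $\Lambda$ be the multiplicative preprojective algebra of $Q$ with parameters $\theta^{-\e_j}$, $j\in I$. All modules are finite-dimensional. We use the following results of Crawley-Boevey and Shaw \cite{CBS}.

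(M1) We have $\dim{\rm Ext}^1(X,Y)=\dim{\rm Hom}(X,Y)+\dim{\rm Hom}(Y,X)-(\underline{\dim}\,X,\underline{\dim}\,Y)$ (Theorem 1.6).

(M2) The dimension vector $\gamma$ of a simple module lies in $R^+$. The real roots with $\gamma_0\leq n$ which occur are the elements $\alpha\in\Delta$, each for a unique simple module $S_\alpha$. If $\gamma$ is imaginary and occurs, the simple modules of dimension $\gamma$ depend on $2p(\gamma)$ parameters (Lemma 1.5 and Theorems 1.8--1.10).

(M3) Every simple root $\beta\in\B$ is the dimension vector of a simple module. This follows from Theorem 1.1 of \cite{CBS}. Indeed the inequalities $(\beta,\alpha)\leq0$, for $\alpha\in J$, say that $\beta$ is the vector attached to some conjugacy classes with eigenvalues among the $\xi_{ij}$.

(M4) A module $X$ defines matrices $A_i=\xi_{i1}(1+a_ia_i^*)$ on $X_0$ with product $1$, where $a_i$ is the arrow from $[i,1]$ to $0$. This identifies the solutions of (\ref{DS}) with the modules of dimension $v$ whose inward arrows are injective and whose outward arrows are surjective. Irreducible solutions correspond to simple modules (\S8).

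The kernels of the composite maps $X_{[i,j]}\to X_0$ form a submodule supported on the legs, and there is a dual statement for cokernels. The simple modules supported on the legs are the $S_\alpha$ with $\alpha\in J$. So the condition in (M4) says that no $S_\alpha$ with $\alpha\in J$ is a submodule or a quotient of $X$.

We also need the local structure of the category of $\Lambda$-modules.

\begin{theorem}\label{local}
Let $T_1,\dots,T_r$ be pairwise non-isomorphic simple $\Lambda$-modules. Let $Q'$ be a quiver whose double has $\dim{\rm Ext}^1(T_a,T_b)$ arrows from $a$ to $b$. Then the category of $\Lambda$-modules with composition factors among the $T_a$ is equivalent to the category of nilpotent $\Pi_{Q'}$-modules, with $T_a$ corresponding to the simple module at $a$.
\end{theorem}

For a 2-Calabi--Yau algebra this is the formality of the Yoneda algebra of $\bigoplus_aT_a$; see \cite[\S6.4]{BGV} and \cite[\S1.3]{D}. The multiplicative preprojective algebra of a connected quiver containing a cycle is 2-Calabi--Yau \cite[Theorem 1.2]{KaS}. We reduce to this case by adding to $Q$ a vertex joined twice to $0$, since the $\Lambda$-modules are the modules over the new algebra which vanish at that vertex.

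\begin{proof}[Proof of Theorem \ref{classes}]
Let $X$ be the module of a solution. List with multiplicity its composition factors $T_1,\dots,T_s$ other than the $S_\alpha$, and put $\beta_u=\underline{\dim}\,T_u$. By (M1) we have $-(\beta_u,\alpha)=\dim{\rm Ext}^1(T_u,S_\alpha)\geq0$, so $\beta_u\in\B$. Apply Theorem \ref{local} to all the $S_\alpha$ and to the distinct $T_u$. We get a nilpotent $\Pi_{Q'}$-module $X'$. Choose bases of its vertex spaces adapted to a composition series, so that all arrows act by strictly triangular matrices.

We now make a module $X''$ for the graph $\Gamma(\beta_1,\dots,\beta_s)$. At the vertices of $\Delta$ we keep the spaces of $X'$. The spaces at the other vertices are split into their basis lines, one line for each $\infty_u$. The arrows between these vertices and $\Delta$ are split into their components. The loops and the arrows which do not meet $\Delta$ are discarded.

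The preprojective relations at the vertices of $\Delta$ are unchanged. The relation at $\infty_u$ asks for the vanishing of a diagonal entry of a signed sum of products of strictly triangular matrices, so it holds. The module $X''$ is nilpotent. Its socle and top at the vertices of $J$ are those of $X'$, hence zero. By Lemma \ref{basis}(ii),
$$
(U(\fv)\otimes L(\beta_1)\otimes\cdots\otimes L(\beta_s))[v]\neq0.
$$
The module $\bigotimes_uL(\beta_u)$ is a direct sum of modules $L(\beta)$ with $\beta\in\sum_u\beta_u+\N\Delta$. So there is $\beta\in\B$ with $\bB(\beta)\neq\emptyset$ and $D(\beta)\geq\sum_up(\beta_u)$.

The point of $\mathcal M$ defined by $X$ is determined by its composition factors. For given dimension vectors these depend on $2\sum_up(\beta_u)$ parameters, by (M2). Hence $\dim\mathcal M\leq2\max\{D(\beta)\mid\bB(\beta)\neq\emptyset\}$.

Conversely, assume that $\bB(\beta)\neq\emptyset$, and take $\beta_1,\dots,\beta_s$ as in Lemma \ref{tensor}. By Lemma \ref{basis} there is a module $X''$ as in condition (c). By (M2) and (M3) we can choose pairwise non-isomorphic simple modules $T_u$ of dimensions $\beta_u$, and we choose them arbitrarily. The quiver $Q'$ of the $S_\alpha$ and the $T_u$ is obtained from $\Gamma(\beta_1,\dots,\beta_s)$ by adding loops at the new vertices and edges between them. Letting the added arrows act by zero, we make $X''$ a nilpotent $\Pi_{Q'}$-module.

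Theorem \ref{local} turns it into a $\Lambda$-module of dimension $v$ with no submodule or quotient $S_\alpha$, $\alpha\in J$. This is a solution of (\ref{DS}). Each $T_u$ is determined by its irreducible tuple of matrices, which is a summand of the semisimplified solution. Varying the $T_u$, we get $\dim\mathcal M\geq2\sum_up(\beta_u)\geq2D(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Assertions (i) and (ii) follow from Theorems \ref{main} and \ref{classes}. An irreducible solution gives a simple module of dimension $v$, so $v\in\B$ or $v\in\Delta$ by (M1) and (M2). In the first case $e_\infty\in\bB(v)^\sigma$. In the second case $e_ve_\infty\in\bB(0)^\sigma$. So (iii) follows from Theorem \ref{main}(ii).
\end{proof}

\subsection{The unipotent case}

\begin{proof}[Proof of Corollary \ref{degree}]
The assumption says that $v\in\B$, so $\bB(v)\neq\emptyset$. If $\bB(\beta)\neq\emptyset$, then $v\in\beta+\N\Delta$ and so $D(\beta)\leq D(v)$. Thus the degree is $D(v)$, which is given by Lemma \ref{roots}.
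\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
(i) We must decide when $C_{\mu^1}\cdots C_{\mu^k}$ contains a regular unipotent matrix. The inequality is necessary, because ${\rm rk}(A_1\cdots A_k-1)\leq\sum_i{\rm rk}(A_i-1)=\sum_i(n-\mu^i_1)$.

Conversely, choose integers $0\leq r_i\leq n-\mu^i_1$ with sum $n-1$, and say that $r_1$ is the largest. We colour the $n-1$ edges of the path $1,2,\dots,n$, using the colour $i$ exactly $r_i$ times. If $2r_1\leq n$, we do so with no two adjacent edges of the same colour. If $2r_1>n$, we cut the path into $n-r_1$ intervals whose sizes differ by at most one. We give the colour $1$ to the edges inside the intervals, and the other colours to the remaining edges, which are pairwise non-adjacent.

In both cases, the edges of colour $i$ group the vertices into $n-r_i\geq\mu^i_1$ intervals whose sizes differ by at most one. The partition formed by these sizes is dominated by $(\mu^i)'$, which has only $\mu^i_1$ parts. By the Green--Klein theorem \cite[\S2]{F} and Pieri's rule, a nilpotent $\C[z]$-module of type $(\mu^i)'$ therefore has a filtration whose successive quotients are cyclic, of these sizes in this order. So there is an upper unitriangular $A_i\in C_{\mu^i}$ whose $(j,j+1)$ entry is non-zero whenever the edge $\{j,j+1\}$ has colour $i$.

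Conjugate each $A_i$ by a general diagonal matrix. The superdiagonal of $A_1\cdots A_k$ is the sum of the superdiagonals, so it has no zero entry. The product is then regular unipotent.

(ii) Take $g=0$, $k=3$ and spaces $E_1,E_2,E_3$ of dimension $n$. By \cite[Proposition 1.2.1]{L2} and (\ref{char}), the integer $U_\muhat(1)$ is the multiplicity of $\bigotimes_iS_{\mu^i}(E_i)$ in $\Sym\fu$. The module $\fu$ contains $E_1\otimes E_2\otimes E_3$ and $\Lambda^2E_1\otimes\Lambda^2E_2\otimes\Lambda^2E_3$, which correspond to the highest roots of $A_1$ and $D_4$ \cite[\S3.5]{L2}. Write $n=a+2b$. By Cauchy's formula, $\Sym\fu$ contains
$$
\big(S_\eta E_1\otimes S_\zeta\Lambda^2E_1\big)\otimes\big(S_\eta E_2\otimes S_\zeta\Lambda^2E_2\big)\otimes\big(S^aE_3\otimes S^b\Lambda^2E_3\big)
$$
for all partitions $\eta$ of $a$ and $\zeta$ of $b$.

The module $S^b\Lambda^2E_3$ contains every Schur module of size $2b$ with even columns. So by Pieri's rule the last factor contains $S_\nu E_3$. Next, $S_\mu E_1$ occurs in $E_1^{\otimes a}\otimes(\Lambda^2E_1)^{\otimes b}$ if and only if $\mu\unlhd(a+b,b)$, that is, if and only if $2\mu_1\leq n+a$. In that case it occurs in the first factor for some $(\eta,\zeta)$. For the same pair, $S_\mu E_2$ occurs in the second factor. Hence $U_{(\mu,\mu,\nu)}\neq0$.

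(iii) Since $a\equiv n\pmod2$, we have $n+a\geq2\lceil n/2\rceil$ for every $\nu$. So the first assertion follows from (ii). The second follows from (i).
\end{proof}

\subsection{Example}\label{ex}

Let $n=2$, $g=0$ and $q\equiv2\pmod3$. Let $\pi$ be the cuspidal character attached to the orbit $\{\xi,\xi^{-1}\}$, where $\xi$ has order $3$. It is a character of ${\rm PGL}_2(\F_q)$. Its values are $q-1$ at the identity, $-1$ on the other unipotent elements, $0$ on the regular split elements, and $-\xi(z)-\xi(z)^{-1}$ on a regular element $z$ of the non-split torus.

For the triple $(\pi,\pi,\pi)$ the quiver is $D_4$, the set $\Delta$ consists of two adjacent roots exchanged by $\sigma$, and $\B=\{0\}$. The set $\bB(0)$ has two elements, which are exchanged by $\sigma$. Theorem \ref{main} gives $\langle\pi^{\otimes3},1\rangle=0$, in agreement with the values above. Yet (\ref{DS}) is solved by $A_1=A_2=A_3={\rm diag}(\xi,\xi^{-1})$. So Theorem \ref{compare}(ii) does not extend to all irreducible characters.

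For $(\pi,\pi,\pi,\St)$ the quiver is $\tilde D_4$ and $\B=\{0,v\}$. The set $\bB(0)^\sigma$ is empty by claim (1) in \S\ref{signs}, and $\bB(v)^\sigma$ has one element. The values above give
$$
c_v(q)=\langle\pi^{\otimes3}\otimes\St,1\rangle=\frac{(q-1)^2}{q+1}+\frac{2(q+1)-8}{2(q+1)}=q-2.
$$
This polynomial has a negative coefficient and vanishes at $q=2$. So neither part of Theorem \ref{main}(iii) extends to all irreducible characters, and the bound on $q$ in Theorem \ref{main}(ii) cannot be removed.

\end{document}
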